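\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wt}{\widetilde}

\title{A permutation basis for the $K$-theory of toric varieties}
\author{Claude}
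\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Merkurjev and Panin showed that the Grothendieck group of a smooth projective toric variety is a direct summand of a permutation module for the symmetries of the fan. We prove that it is always a permutation module, answering the question left open by their work, and deduce that over any field such a variety has the $K$-theory of a separable algebra. The proof compares two ways of cutting up a compact $G$-manifold mirror to the variety, each indexed by a finite $G$-set, and reaches the higher $K$-groups through spectral Mackey functors.
\end{abstract}
\maketitle

\section{Introduction}

The Grothendieck group of a smooth projective toric variety $X$ is free of finite rank, and a finite group $G$ of symmetries of the fan acts on it. Does it have a basis which $G$ permutes? The question comes from arithmetic, where $G$ is a Galois group. In \cite{MP}, Merkurjev and Panin prove that $K_0(X)$ is a direct summand of a permutation module, and that over any field the $K$-theory of a smooth projective toric variety is a direct summand of that of a separable algebra. Whether $K_0(X)$ is itself a permutation module has become known as the question of Merkurjev--Panin \cite{Xie,BDM,CT}.

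The usual bases, such as those given by an affine paving or by Kawamata's exceptional collections \cite{Kawamata}, depend on choices which break the symmetry. Invariant bases have been found for surfaces \cite{Xie}, for toric Fano threefolds and some Fano varieties of higher dimension \cite{BDM}, and for Losev--Manin spaces \cite{CT}. With rational coefficients the question goes back to Stanley, and Stembridge answered it when the stabilizer of each cone fixes that cone pointwise \cite{Stembridge}. To our knowledge, the integral question has remained open in every dimension greater than two. We answer it in general, and in a torus-equivariant form.

\begin{introtheorem}[Theorem \ref{thm:main}]\label{intro:A}
Let $X$ be the toric variety of a smooth projective fan $\Delta$, with torus $T$ and character lattice $M$. Let $G$ be a finite group acting on $\Delta$ by lattice automorphisms. There is a finite $G$-set $Z$ such that
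\[
K_0(X)\cong \ZZ[Z]
\]
as $G$-modules. Moreover, $K_0^T(X)$ has a $\ZZ$-basis which is permuted by $M\rtimes G$, and on which $M$ acts freely with quotient $Z$.
\end{introtheorem}

By the Chern character, $H^*(X(\CC);\QQ)$ is then a permutation representation as well. We recall a recent announcement of this rational consequence by means of toric mirror symmetry. We have not been able to consult it, and we claim no priority for the rational statement.

Our approach has a parallel in equivariant cut-and-paste theory. Calle and Chan \cite{CC}, building on \cite{SKG}, let $G$-manifolds vary over finite $G$-sets. Restriction and transfer then satisfy the Beck--Chevalley condition, so cut-and-paste $K$-theory becomes a genuine $G$-spectrum and the equivariant Euler characteristic respects transfers. We work with a compact $G$-manifold mirror to $X$, which we cut up in two ways. The pieces of the first decomposition lie over the $G$-set of cones, and they compute $K_0^T(X)$. The pieces of the second are disks lying over a $G$-set $Z$, and the Beck--Chevalley formula shows that their contributions split. Comparing Euler characteristics identifies $Z$.

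\begin{introtheorem}[Theorem \ref{thm:marks}]\label{intro:B}
For $\sigma\in\Delta$, let $M_\sigma=M\cap\sigma^\perp$ and $\TT_\sigma=(M_\sigma\otimes\RR)/M_\sigma$. The $G$-set $Z$ can be chosen so that its class in the Burnside ring is the equivariant Euler characteristic of $\coprod_\sigma\TT_\sigma$.
\end{introtheorem}

The construction of \cite{CC} also applies with perfect complexes in place of manifolds. For a Galois extension $E/k$ with group $G$, it gives the genuine $G$-spectrum $K_G(X)$ of Barwick and Merling \cite{Barwick,Merling}, whose $H$-fixed points are $K(X_{E^H})$. Using the second half of Theorem \ref{intro:A}, we improve the direct summand of Merkurjev and Panin to an equivalence.

\begin{introtheorem}[Theorem \ref{thm:arith}]\label{intro:C}
Let $X$ be a smooth projective toric variety over a field $k$, split by a finite Galois extension with group $G$. There is a separable $k$-algebra $B$ and an equivalence of genuine $G$-spectra
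\[
K_G(B)\simeq K_G(X).
\]
In particular $K_*(X)\cong K_*(B)$. If $X$ has a rational point, then $B$ can be taken to be the \'etale algebra corresponding to $Z$.
\end{introtheorem}

The geometric ingredients have precedents. Our Morse function is a perturbation of the mirror potential of Givental and Hori--Vafa, restricted to a large multiple of the moment polytope as in Abouzaid's work \cite{Abouzaid}. Iritani identified $K_0(X)$ with the lattice of Lefschetz thimbles when $X$ is weak Fano \cite{Iritani}, and our first decomposition is a homological form of the coherent--constructible correspondence \cite{FLTZ}. Invariant Morsifications for real representations were studied by Roberts \cite{Roberts}. The compact tori $\TT_\sigma$ appear in the computation of the $K$-theory of algebraic tori in \cite{BCJR}. We prove what we need from these sources directly. We do not treat non-projective fans, nor do we show that the basis comes from an exceptional collection.

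Section \ref{sec:toric} describes $K_0^T(X)$ as a homology group, and Section \ref{sec:mackey} collects the facts we need about Mackey functors. Theorems \ref{intro:A} and \ref{intro:B} are proved in Section \ref{sec:mirror}, and Theorem \ref{intro:C} in Section \ref{sec:arith}.

\section{$K$-theory of toric varieties}\label{sec:toric}

We begin by fixing notation and recalling two presentations of equivariant $K$-theory. Let $N$ be a lattice of rank $n\geq1$ with dual $M$, and let $\Delta$ be a smooth projective fan in $N_\RR$. Write $R$ for its set of rays and $v_\rho\in N$ for the primitive generator of $\rho\in R$. We identify a cone with its set of rays, so that $\Delta$ is a simplicial complex on $R$ containing the empty simplex. Smoothness says that pairing with the $v_\rho$ gives an isomorphism $M/M_\sigma\cong\ZZ^\sigma$ for each cone $\sigma$.

Let $X$ be the associated toric variety over a field. Write $D_\rho$ for the invariant prime divisors and $x_\rho\in K_0^T(X)$ for the class of $\mathcal O(-D_\rho)$. For $e\in\ZZ^R$ put $x^e=\prod_\rho x_\rho^{e_\rho}$. We regard $M$ as a subgroup of $\ZZ^R$ by $u\mapsto(\langle u,v_\rho\rangle)_\rho$.

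\begin{theorem}[{\cite[Section 6]{VV}, \cite{MP}}]\label{thm:VV}\leavevmode
\begin{enumerate}
\item Restriction to the fixed points identifies $K_0^T(X)$ with the ring of tuples $(c_\sigma)$, indexed by the maximal cones, such that $c_\sigma\in\ZZ[M]$ and any $c_\sigma$ and $c_{\sigma'}$ have the same image in $\ZZ[M/M_{\sigma\cap\sigma'}]$.
\item The ring $K_0^T(X)$ is the quotient of $\ZZ[x_\rho^{\pm1}:\rho\in R]$ by the elements $\prod_{\rho\in I}(x_\rho-1)$ for $I\notin\Delta$. A character $u\in M$ acts as multiplication by $x^u$.
\item The forgetful map induces an isomorphism $K_0^T(X)\otimes_{\ZZ[M]}\ZZ\cong K_0(X)$.
\end{enumerate}
\end{theorem}

It is enough to impose the conditions in (1) when $\sigma\cap\sigma'$ is a wall, that is, a cone of codimension one. Indeed, since $\Delta$ is complete, any two maximal cones containing a cone $\tau$ are joined by a chain of such cones in which neighbors share a wall.

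Now let $G$ be a finite group acting on $N$ and preserving $\Delta$. We write $\det$ for the determinant character of $M$ and put $\wt G=M\rtimes G$. This group acts on $K_0^T(X)$, and the identifications above are equivariant.

\begin{lemma}\label{lem:lift}
For $H\leq G$, every $H$-invariant element of $K_0^T(X)$ is an integral combination of sums of $H$-orbits of monomials $x^e$.
\end{lemma}
\begin{proof}
The Laurent polynomial ring has a basis consisting of the products $\prod_{e_\rho\neq0}(x_\rho^{e_\rho}-1)$ for $e\in\ZZ^R$, and $G$ permutes this basis. The ideal of relations is spanned by those products for which the support of $e$ is not a cone. So the quotient map has an equivariant additive section, and invariant classes lift to invariant Laurent polynomials.
\end{proof}

\begin{definition}
Let $\widehat\Delta$ be the simplicial complex on $R\times\ZZ$ whose simplices are the graphs of functions $\sigma\to\ZZ$, for $\sigma\in\Delta$. The group $\wt G$ acts on it by
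\[
(u,g)\cdot(\rho,j)=(g\rho,\ j+\langle u,v_{g\rho}\rangle).
\]
\end{definition}

\begin{proposition}\label{prop:nerve}
There is an isomorphism of $\wt G$-modules $\wt H_{n-1}(\widehat\Delta)\cong K_0^T(X)\otimes\det$.
\end{proposition}
\begin{proof}
The complex has dimension $n-1$, so the left side is the group of reduced $(n-1)$-cycles. The simplices over a maximal cone $\sigma$ are indexed by $\ZZ^\sigma\cong M$, and we orient all of them using a fixed orientation of $N_\RR$. A chain is then a tuple $(c_\sigma)$ of elements of $\ZZ[M]$, and $\wt G$ acts as in Theorem \ref{thm:VV}(1), twisted by $\det$.

The simplices over a wall $\tau$ are indexed by $M/M_\tau$, and the two maximal cones $\sigma,\sigma'$ containing $\tau$ induce opposite orientations on it. Up to sign, the part of the boundary over $\tau$ is therefore the image of $c_\sigma-c_{\sigma'}$ in $\ZZ[M/M_\tau]$. Thus the cycles are the tuples of Theorem \ref{thm:VV}(1).
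\end{proof}

\section{Mackey functors}\label{sec:mackey}

Following \cite{CC}, we regard a compact $G$-manifold $Q$ with an equivariant map to a finite $G$-set $I$ as a family $(Q_i)_{i\in I}$. Families are restricted by pullback and transferred by composition. The Beck--Chevalley condition says that restricting a transfer gives the transfer of a restriction, formed over the pullback of $G$-sets. We use this principle for Euler characteristics, for permutation modules, and for perfect complexes.

The \emph{equivariant Euler characteristic} $\chi^G(Q)$ is the element of the Burnside ring whose mark at $H\leq G$ is $\chi(Q^H)$. For the transfer of a family over $I$ to a point, we have
\begin{equation}\label{eq:transfer}
\chi(Q^H)=\sum_{i\in I^H}\chi(Q_i^H).
\end{equation}
For modules, the principle gives the following standard lemma.

\begin{lemma}\label{lem:split}
Let $\Gamma$ be a group, and let $J_1,\dots,J_s$ be $\Gamma$-sets with finite stabilizers. A $\Gamma$-module which has a filtration with quotients $\ZZ[J_1],\dots,\ZZ[J_s]$ is isomorphic to $\ZZ[J_1\amalg\dots\amalg J_s]$.
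\end{lemma}
\begin{proof}
Let $H\leq\Gamma$ be finite and let $J$ be any $\Gamma$-set. The restriction of $\ZZ[J]$ to $H$ is a sum of transfers of trivial modules, indexed by the orbits of $\Gamma/H\times J$. Shapiro's lemma gives
\[
\operatorname{Ext}^1_\Gamma(\ZZ[\Gamma/H],\ZZ[J])\cong H^1(H,\ZZ[J])\cong\bigoplus_{j\in H\backslash J}\operatorname{Hom}(H_j,\ZZ)=0.
\]
So each step of the filtration splits.
\end{proof}

\subsection{A spectral Mackey functor of perfect complexes}

Let $E/k$ be a Galois extension with group $G$. A finite $G$-set $I$ determines the \'etale $k$-algebra $k_I=\operatorname{Map}_G(I,E)$. For a map $I\to J$, the base change functor $\Perf(k_J)\to\Perf(k_I)$ has restriction of scalars as a left adjoint. The Beck--Chevalley condition holds because $k_{I\times_JI'}\cong k_I\otimes_{k_J}k_{I'}$. Hence $I\mapsto\Perf(k_I)$ extends to a product-preserving functor on spans of finite $G$-sets \cite{Barwick}.

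\begin{definition}
Let $\mathcal A$ be a small idempotent-complete $k$-linear stable $\infty$-category. We write $K_G(\mathcal A)$ for the genuine $G$-spectrum given by the spectral Mackey functor
\[
I\longmapsto K(\mathcal A\otimes_k\Perf(k_I)).
\]
For a variety or an algebra, we take $\mathcal A$ to be the category of perfect complexes.
\end{definition}

A \emph{correspondence} from $\mathcal A$ to $\mathcal B$ is a class in $K_0$ of the category of exact $k$-linear functors $\mathcal A\to\mathcal B$. Composition of functors induces a bilinear composition of correspondences.

\begin{proposition}\label{prop:corr}
An invertible correspondence from $\mathcal A$ to $\mathcal B$ induces an equivalence $K_G(\mathcal A)\simeq K_G(\mathcal B)$.
\end{proposition}
\begin{proof}
Exact $k$-linear functors induce maps of $G$-spectra, compatibly with composition. We must check that a cofiber sequence of functors $F'\to F\to F''$ gives $K_G(F)\simeq K_G(F')+K_G(F'')$. Let $\mathcal S$ be the category of cofiber sequences in $\mathcal B$. The two outer terms define a map $K_G(\mathcal S)\to K_G(\mathcal B)\times K_G(\mathcal B)$, which is an equivalence at each $I$ by the additivity theorem. Forming the split sequence gives a section, and hence an inverse. So the map induced by the middle term is the sum of those induced by the outer terms.
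\end{proof}

\section{The mirror $G$-manifold}\label{sec:mirror}

We return to the setting of Section \ref{sec:toric}. Most of this section is devoted to the following theorem.

\begin{theorem}\label{thm:main}
There is a $\wt G$-set $\wt Z$, on which $M$ acts freely with finite quotient $Z$, such that $K_0^T(X)\cong\ZZ[\wt Z]$ as $\wt G$-modules. Consequently $K_0(X)\cong\ZZ[Z]$ as $G$-modules.
\end{theorem}

The second sentence follows from the first by Theorem \ref{thm:VV}(3). We construct the manifold first, then cut it up over the cones, and then cut it up into disks.

Since $\Delta$ is projective, it is the outer normal fan of a polytope $P\subset M_\RR$. By taking the Minkowski sum of the $G$-translates of $P$ and moving its barycenter to the origin, we may assume that
\[
P=\{u:\langle u,v_\rho\rangle\leq h_\rho\text{ for all }\rho\},\qquad h_\rho>0,\qquad h_{g\rho}=h_\rho.
\]
The facets indexed by $I\subset R$ have a common point exactly when $I\in\Delta$.

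Let $m=|R|$. Choose $C\geq3/2$ such that $\frac32\sum|c_\nu|\leq C$ whenever $\rho$ is a ray, $\sigma$ is a maximal cone and $v_\rho=\sum_{\nu\in\sigma}c_\nu v_\nu$. Set
\[
a=\frac1{8m},\qquad\epsilon=\frac{a}{16Cm}.
\]
The group $\wt G$ acts on $M_\CC$ by $(u,g)w=gw+2\pi iu$, so $G$ acts on the complex torus $Y=M_\CC/2\pi iM$. For a real parameter $\lambda>0$, define functions on $Y$ by
\[
z_\rho(w)=\exp(\langle w,v_\rho\rangle-\lambda h_\rho),\qquad W_0=\sum_\rho z_\rho,\qquad r=\sum_\rho|z_\rho|.
\]
The group $G$ permutes the $z_\rho$, so $W_0$ and $r$ are invariant.

\begin{definition}
Let $U=\{r\leq1\}\subset Y$. For $I\subset R$, let $A_I$ be the open subset of $U$ on which $\re z_\rho>a$ for all $\rho\in I$, and let $A=\bigcup_\rho A_{\{\rho\}}$. A tilde on a subset of $Y$ denotes its preimage in $M_\CC$.
\end{definition}

\begin{lemma}\label{lem:lambda}
If $\lambda$ is sufficiently large, then the following hold.
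\begin{enumerate}
\item $U$ is a compact manifold with boundary $\{r=1\}$, and $\wt U$ is convex and nonempty.
\item At each point of $U$, the set $\{\rho:|z_\rho|\geq\epsilon\}$ is a cone of $\Delta$.
\item For each cone $\sigma$, the set $\wt A_\sigma$ contains a point of $M_\RR$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $r$ depends only on $\re w$, and it is a proper, strictly convex function of $\re w$. For large $\lambda$ we have $r(0)<1$, so $1$ is a regular value. This proves (1).

If $w\in\wt U$, then $u=\re w/\lambda$ lies in $P$. For $I\notin\Delta$, the function $\max_{\rho\in I}(h_\rho-\langle u,v_\rho\rangle)$ is positive on $P$, so it is bounded below by some $\delta>0$. Hence $|z_\rho|\leq e^{-\lambda\delta}$ for some $\rho\in I$, which gives (2).

For (3) we may assume that $\sigma$ is maximal. Let $u_\sigma$ be the corresponding vertex of $P$, and let $e_\sigma\in M$ pair to $1$ with $v_\rho$ for all $\rho\in\sigma$. At the point $\lambda u_\sigma-\log(2m)e_\sigma$ we have $z_\rho=1/(2m)>a$ for $\rho\in\sigma$. The other $z_\rho$ tend to zero as $\lambda\to\infty$, so this point lies in $\wt U$ for large $\lambda$.
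\end{proof}

We fix such a $\lambda$ from now on. Our first decomposition is the cover of $A$ by the sets $A_{\{\rho\}}$.

\begin{proposition}\label{prop:cones}
The set $A_I$ is empty unless $I\in\Delta$. For $\sigma\in\Delta$, the set $A_\sigma$ is $G_\sigma$-homotopy equivalent to $\TT_\sigma$. There is an isomorphism of $\wt G$-modules
\[
H_n(\wt U,\wt A)\cong K_0^T(X)\otimes\det.
\]
\end{proposition}
\begin{proof}
The first claim follows from Lemma \ref{lem:lambda}(2), as $a>\epsilon$. The set $\wt A_{\{\rho\}}$ is the disjoint union, over $j\in\ZZ$, of the open subsets $A_{\rho,j}\subset\wt U$ defined by
\[
|\im\langle w,v_\rho\rangle-2\pi j|<\frac\pi2,\qquad
\re\langle w,v_\rho\rangle-\lambda h_\rho+\log\cos\im\langle w,v_\rho\rangle>\log a.
\]
These are convex because $\log\cos$ is concave. For a cone $\sigma$, the intersection $A_{\sigma,0}$ of $\wt U$ with the $A_{\rho,0}$ for $\rho\in\sigma$ is nonempty by Lemma \ref{lem:lambda}(3). Since $M\to\ZZ^\sigma$ is onto, its translates by $2\pi iM$ are all the intersections $\bigcap_{\rho\in\sigma}A_{\rho,j_\rho}$.

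It follows that the $A_{\rho,j}$ form an open cover of $\wt A$ by convex sets whose nerve is $\widehat\Delta$. The group $\wt G$ permutes them as it permutes the vertices of $\widehat\Delta$. The Mayer--Vietoris spectral sequence gives a natural, hence equivariant, isomorphism $\wt H_*(\wt A)\cong\wt H_*(\widehat\Delta)$. Since $\wt U$ is contractible, the last claim follows from Proposition \ref{prop:nerve}.

Finally, $A_\sigma=A_{\sigma,0}/2\pi iM_\sigma$. By averaging, $A_{\sigma,0}$ contains a real point $w_0$ fixed by $G_\sigma$. It then contains $w_0+i(M_\sigma\otimes\RR)$. Let $p$ be a $G_\sigma$-equivariant projection of $M_\RR$ onto $M_\sigma\otimes\RR$. The straight line from $w$ to $w_0+ip(\im w)$ defines an $(M_\sigma\rtimes G_\sigma)$-equivariant deformation retraction of $A_{\sigma,0}$, and this descends to the required equivalence.
\end{proof}

The second decomposition comes from Morse theory. To control the boundary of $U$, we use a vector field which moves each of the large coordinates in a prescribed way.

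\begin{lemma}\label{lem:field}
There is a smooth $G$-invariant real vector field $\xi$ on $U$ such that
\[
\xi z_\rho=|z_\rho|-z_\rho/2\quad\text{wherever }|z_\rho|\geq\epsilon,
\]
and such that, on all of $U$,
\[
\Bigl|\xi r-\re W_0+\frac r2\Bigr|\leq\frac a8,\qquad \xi(\re W_0)\geq\frac r2-\frac a8.
\]
\end{lemma}
\begin{proof}
For a maximal cone $\sigma$, the functions $z_\rho$ with $\rho\in\sigma$ are coordinates on $Y$. So there is a unique vector field $\xi_\sigma$ with $\xi_\sigma z_\rho=|z_\rho|-z_\rho/2$ for $\rho\in\sigma$. We have $|\xi_\sigma\log z_\rho|\leq3/2$ for $\rho\in\sigma$, and therefore $|\xi_\sigma\log z_\rho|\leq C$ for every $\rho\in R$.

By Lemma \ref{lem:lambda}(2), the open sets $\{|z_\rho|<\epsilon\text{ for all }\rho\notin\sigma\}$ cover $U$. Glue the $\xi_\sigma$ with a subordinate partition of unity and average over $G$. The resulting field $\xi$ has the first property and satisfies $|\xi z_\rho|\leq C|z_\rho|$ everywhere. Hence
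\[
\xi z_\rho=|z_\rho|-z_\rho/2+\delta_\rho,\qquad|\delta_\rho|\leq2C\epsilon=\frac a{8m}.
\]
Since $\xi|z_\rho|=\re(\bar z_\rho\,\xi z_\rho)/|z_\rho|$, summing over $\rho$ gives the estimate for $\xi r$. In the same way, $\xi(\re W_0)$ differs from $r-\re W_0/2$ by at most $a/8$, and $\re W_0\leq r$.
\end{proof}

An invariant holomorphic function cannot always be approximated by invariant Morse functions. Here it can, because the tangent representations are defined over $\RR$; compare \cite{Roberts}. For $H\leq G$, let $n_H$ be the rank of $M^H$.

\begin{lemma}\label{lem:morsify}
There is a $G$-invariant regular function $\phi$ on $Y$ such that $|\phi|\leq a/8$ and $|\xi\phi|\leq a/8$ on $U$, and such that all critical points of $W_0+\phi$ are nondegenerate.
\end{lemma}
\begin{proof}
The functions $z_\rho^{\pm1}$ embed $Y$ in an affine space. Let $\mathcal P$ be the space of invariant functions on $Y$ given by polynomials of degree at most $3|G|$ in these coordinates. Polynomials of this degree interpolate arbitrary $2$-jets at any $|G|$ points. By averaging, for $y\in Y$ with stabilizer $H$, the space $\mathcal P$ surjects onto the $H$-invariant $2$-jets at $y$. In the linear coordinate $w$, these jets form the space
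\[
\CC\oplus N_\CC^H\oplus(\operatorname{Sym}^2N_\CC)^H.
\]
The last summand contains a nondegenerate form, namely the complexification of an invariant inner product on $M_\RR$. So the $\phi\in\mathcal P$ for which $y$ is a degenerate critical point of $W_0+\phi$ form a subvariety of codimension at least $n_H+1$.

The points with stabilizer $H$ form a variety of dimension at most $n_H$. Taking the union over these points and over all $H$, we find that the bad $\phi$ lie in a proper subvariety of $\mathcal P$. Any sufficiently small $\phi$ outside this subvariety will do.
\end{proof}

Put $f=\re(W_0+\phi)$ and $U_t=\{y\in U:f(y)\geq t\}$, and write $U^+=U_{1/4}$. Let $Z$ be the $G$-set of critical points of $W_0+\phi$ in $U$. These are also the critical points of $f$, and there are finitely many of them.

\begin{proposition}\label{prop:flow}\leavevmode
\begin{enumerate}
\item The set $Z$ lies in the interior of $U$, and $f<1/4$ on $Z$.
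\item At each point of $\partial U$ with $f\leq1/4$, the vector $\xi$ points strictly inward and $\xi f>0$.
\item The set $U^+$ is a $G$-equivariant deformation retract of $A$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\xi f\geq r/2-a/4$, so $\xi f\geq a/4$ wherever $r\geq a$. At a point of $Z$ we therefore have $r<a$ and $f<a+a/8<1/4$, which proves (1). If $r=1$ and $f\leq1/4$, then
\[
\xi r\leq\frac14+\frac a8-\frac12+\frac a8<0,
\]
which proves (2).

On $U^+$ we have $\re W_0>1/8=ma$, so $U^+\subset A$. Now take a point of $A_{\{\rho\}}$ with $f<1/4$, and follow $\xi$ forward as long as $f\leq1/4$. The trajectory stays in $U$ by (2). It stays in $A_{\{\rho\}}$, because on that set $\xi(\re z_\rho)=|z_\rho|-\re z_\rho/2>0$. In particular $r>a$ along it, so $\xi f\geq a/4$. The trajectory thus reaches the level $f=1/4$ transversally, in a finite time which depends continuously on the starting point. This gives (3).
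\end{proof}

\begin{proposition}\label{prop:disks}
Let $t<t'\leq1/4$ lie outside $f(Z)$, and suppose that $(t,t')$ contains at most one element of $f(Z)$. Then $U_t$ deformation retracts equivariantly onto a space obtained from $U_{t'}$ by attaching a family of disks $D(V_y)$, indexed by the points $y\in Z$ with $t<f(y)<t'$. Each $V_y$ is isomorphic to $M_\RR$ as a representation of $G_y$.
\end{proposition}
\begin{proof}
Use Proposition \ref{prop:flow}(1,2), a partition of unity and averaging to choose an invariant vector field on $\{f\leq1/4\}$ with three properties: it points strictly inward along $\partial U$, it is a gradient field for $f$ near $Z$, and it increases $f$ away from $Z$. Its forward trajectories cannot leave $U$ while $f\leq1/4$. The usual deformation arguments of Morse theory for $-f$ use only these forward trajectories and a local model at the interior critical points; see \cite[Section 3]{Milnor}, and \cite[Section 4]{Wasserman} for the equivariant version. They give the retraction, where $V_y\subset T_yY$ is a $G_y$-invariant maximal subspace on which the Hessian $q$ of $f$ is positive definite.

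The form $q$ is the real part of a nondegenerate complex quadratic form, so $q(iv)=-q(v)$. Hence $q$ has signature $(n,n)$ and is negative definite on $iV_y$. It follows that $V_y\otimes\CC\cong V_y\oplus iV_y=T_yY\cong M_\CC$ as representations of $G_y$. So $V_y$ and $M_\RR$ have the same character.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose levels $1/4=t_0>t_1>\dots>t_s$ outside $f(Z)$ which separate the critical values, with $U_{t_s}=U$. Let $Z_j$ be the set of critical points with values between $t_j$ and $t_{j-1}$. The retractions of Proposition \ref{prop:disks} lift to $\wt G$-equivariant retractions in $\wt U$, with one $n$-disk for each $w\in\wt Z$. If $w$ lies over $y$, then $\wt G_w$ maps isomorphically to $G_y$, and it acts on the orientation of the disk through $\det$. Therefore $H_*(\wt U_{t_j},\wt U_{t_{j-1}})$ is concentrated in degree $n$, where it is $\ZZ[\wt Z_j]\otimes\det$.

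By induction on $j$, the long exact sequences of the triples $(\wt U_{t_j},\wt U_{t_{j-1}},\wt U^+)$ are short exact sequences in degree $n$. Hence $H_n(\wt U,\wt U^+)\otimes\det$ has a filtration with quotients $\ZZ[\wt Z_j]$. By Lemma \ref{lem:split} it is isomorphic to $\ZZ[\wt Z]$. On the other hand, Propositions \ref{prop:flow}(3) and \ref{prop:cones} give
\[
H_n(\wt U,\wt U^+)\otimes\det\ \cong\ H_n(\wt U,\wt A)\otimes\det\ \cong\ K_0^T(X).\qedhere
\]
\end{proof}

\begin{remark}
The splitting already takes place in genuine $G$-spectra. By Proposition \ref{prop:disks}, the spectrum $S^{-M_\RR}\wedge U/U^+$ is built from orbits in degree zero. The attaching maps vanish because suspension spectra are connective, so this spectrum is $\Sigma^\infty_+Z$.
\end{remark}

We now compute the equivariant Euler characteristic from each of the two decompositions.

\begin{theorem}\label{thm:marks}
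In the Burnside ring, $[Z]=\chi^G(\coprod_{\sigma\in\Delta}\TT_\sigma)$. Explicitly, for every $H\leq G$,
\[
|Z^H|=\sum_{\sigma\in\Delta^H,\ M_\sigma^H=0}|H^1(H,M_\sigma)|.
\]
\end{theorem}
\begin{proof}
Each $V_y^H$ with $y\in Z^H$ has dimension $n_H$. Applying \eqref{eq:transfer} to the family of disks over $Z$ and to their boundaries, and using Proposition \ref{prop:flow}(3), we obtain
\[
\chi(U^H)-\chi(A^H)=(-1)^{n_H}|Z^H|.
\]
On $U^H$ we have $z_{h\rho}=z_\rho$ for $h\in H$. So $A^H$ is covered by the open sets $A_O^H$, where $O$ runs over the $H$-orbits in $R$. Inclusion--exclusion and Proposition \ref{prop:cones} give
\[
\chi(U^H)-\chi(A^H)=\sum_{\sigma\in\Delta^H}(-1)^{|\sigma/H|}\chi(\TT_\sigma^H).
\]
Here $\TT_\sigma^H$ is a compact Lie group whose dimension is the rank of $M_\sigma^H$, namely $n_H-|\sigma/H|$. Its Euler characteristic vanishes unless this number is zero, in which case $\TT_\sigma^H\cong H^1(H,M_\sigma)$. So every sign in the sum may be replaced by $(-1)^{n_H}$. We conclude that $|Z^H|=\sum_{\sigma\in\Delta^H}\chi(\TT_\sigma^H)$, and \eqref{eq:transfer} finishes the proof.
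\end{proof}

\begin{example}
Let $X$ be the del Pezzo surface of degree six, and let $G$ be the symmetry group of its fan, which has order twelve. The formula gives $|Z|=6$, $|Z^{C_3}|=3$ and $|Z^G|=1$. So $Z$ has orbits of sizes $1$, $2$ and $3$, in agreement with the known basis of line bundles \cite{Xie}.
\end{example}

\section{Descending to an arbitrary field}\label{sec:arith}

Let $X$ be a smooth projective toric variety over a field $k$. This means that a $k$-torus $T$ acts on $X$ with a dense open orbit which is a $T$-torsor. Let $E/k$ be a finite Galois extension, with group $G$, which splits both $T$ and this torsor. Then $X_E$ is the toric variety of a smooth projective fan $\Delta$ on which $G$ acts, and $G$ permutes the divisors $D_\rho$ as it permutes the rays. Since $K_0(X_E)$ is generated as a ring by the $x_\rho^{\pm1}$, the Galois action on it is the action of Section \ref{sec:toric}. Let $(b_w)_{w\in\wt Z}$ be the basis of $K_0^T(X_E)$ given by Theorem \ref{thm:main}, and let $(b_y)_{y\in Z}$ be the resulting basis of $K_0(X_E)$.

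\begin{theorem}\label{thm:arith}
There is a separable $k$-algebra $B$ with center $k_Z$ and an invertible correspondence from $\Perf(B)$ to $\Perf(X)$. Hence $K_G(B)\simeq K_G(X)$. If $X(k)\neq\varnothing$, then $B$ is Morita equivalent to $k_Z$.
\end{theorem}

The classes $b_y$ need not descend to their fields of definition. However, the torus-equivariant form of Theorem \ref{thm:main} shows that they do so after twisting by a line bundle.

\begin{lemma}\label{lem:descend}
Let $y\in Z$, $H=G_y$ and $L=E^H$. There is a line bundle $\mathcal L$ on $X_E$ with $H$-invariant isomorphism class, and a class $\eta\in K_0(X_L)$, such that $b_y=[\mathcal L]\cdot\eta_E$.
\end{lemma}
\begin{proof}
Choose $w\in\wt Z$ over $y$. Its stabilizer has the form $\{(c(h),h):h\in H\}$ for a cocycle $c\colon H\to M$. As in Lemma \ref{lem:split}, we have $H^1(H,\ZZ^R)=0$, so $c(h)=d-hd$ for some $d\in\ZZ^R$. Put $\mathcal L=\mathcal O(-\sum d_\rho D_\rho)$. Its isomorphism class is invariant because $d-hd\in M$.

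The equation $x^{c(h)}h(b_w)=b_w$ says that $x^{-d}b_w$ is $H$-invariant. By Lemma \ref{lem:lift}, it remains to show that the sum of the $H$-orbit of a monomial $x^e$ has image in $K_0(X_E)$ coming from $K_0(X_L)$. The divisor $-\sum e_\rho D_\rho$ is defined over the fixed field $L'$ of $H_e$, so it gives a line bundle on $X_{L'}$. By the Beck--Chevalley formula, the transfer of this line bundle to $X_L$ restricts to the orbit sum.
\end{proof}

\begin{proposition}\label{prop:kappa}
There is a separable algebra $B$ with center $k_Z$ and a correspondence $\kappa$ from $\Perf(B)$ to $\Perf(X)$ which induces an isomorphism $K_0(B_E)\to K_0(X_E)$. If $X(k)\neq\varnothing$, then $B$ is Morita equivalent to $k_Z$.
\end{proposition}
\begin{proof}
Choose one point $y$ in each orbit of $Z$, and keep the notation of Lemma \ref{lem:descend}. Let $\mathcal E$ be the pushforward of $\mathcal L$ to $X_L$. Then $\mathcal E_E\cong\mathcal L^{\oplus|H|}$, so $B_y=\End(\mathcal E)$ is a central simple $L$-algebra of degree $|H|$. If $X$ has a rational point, then $B_y$ acts on the fiber of $\mathcal E$ there. This fiber has dimension $|H|$ over $L$, so in that case $B_y$ is split.

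Let $\pi\colon X_L\to X$ be the projection. A perfect complex $\mathcal F$ on $X_L$ defines a functor
\[
\Perf(B_y)\to\Perf(X),\qquad Q\longmapsto\pi_*\bigl((Q\otimes_{B_y}\mathcal E)\otimes\mathcal F\bigr).
\]
This is exact in $\mathcal F$, so $\eta$ defines a correspondence $\kappa_y$. The algebra $B_y\otimes_kE$ is a product of matrix algebras over $E$, indexed by $G/H$. The simple module of the factor indexed by the identity coset is sent to $[\mathcal L]\cdot\eta_E=b_y$. By Galois equivariance, the one indexed by $gH$ is sent to $b_{gy}$. Now take $B=\prod B_y$ and $\kappa=\sum\kappa_y$.
\end{proof}

\begin{lemma}\label{lem:faithful}
Let $\mathcal A$ be $\Perf(B)$ or $\Perf(X)$. The Euler form on $K_0(\mathcal A_E)$ is unimodular. A correspondence from $\mathcal A$ to itself which acts bijectively on $K_0(\mathcal A_E)$ is invertible.
\end{lemma}
\begin{proof}
The ring of correspondences is $K_0(B^{\mathrm{op}}\otimes_kB)$ or $K_0(X\times X)$. The first is torsion-free because the algebra is semisimple. The second is torsion-free because $X\times X$ is a smooth projective toric variety, so that its $K_0$ is a summand of $K_0$ of a separable algebra \cite{MP}. Transfer after restriction is multiplication by $[E:k]$, so in both cases the ring embeds in the ring of correspondences over $E$.

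We claim that the Euler form is unimodular and that the ring of correspondences over $E$ is $\End_\ZZ(K_0(\mathcal A_E))$. This is clear for $B_E$, which is a product of matrix algebras. For $X_E$, Theorem \ref{thm:VV} applied to the product fan gives $K_0(X_E\times X_E)\cong K_0(X_E)^{\otimes2}$. Writing the class of the diagonal as $\sum\alpha_j\otimes\beta_j$, we get $\gamma=\sum\chi(\gamma\alpha_j)\beta_j$ for every $\gamma\in K_0(X_E)$. So the pairing $\chi(\gamma\gamma')$ is perfect, and both claims follow.

The ring of correspondences is thus a subring of a matrix ring over $\ZZ$. By the Cayley--Hamilton theorem, the inverse of an invertible integer matrix is an integral polynomial in that matrix.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
Both categories are smooth and proper over $k$, so every exact $k$-linear functor between them has a right adjoint. Passing to right adjoints preserves cofiber sequences up to reversal and commutes with base change. It therefore turns the correspondence $\kappa$ of Proposition \ref{prop:kappa} into a correspondence $\kappa'$ in the opposite direction. Over $E$, the maps induced by $\kappa$ and $\kappa'$ on $K_0$ are adjoint for the Euler forms. These forms are unimodular and $\kappa$ acts bijectively, so $\kappa'$ acts bijectively too.

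By Lemma \ref{lem:faithful}, both $\kappa'\kappa$ and $\kappa\kappa'$ are invertible. Hence $\kappa$ is invertible, and Proposition \ref{prop:corr} gives the equivalence of genuine $G$-spectra.
\end{proof}

\begin{thebibliography}{MNS+25}

\bibitem[Abo06]{Abouzaid} M.~Abouzaid, \emph{Homogeneous coordinate rings and mirror symmetry for toric varieties}, Geom. Topol. 10 (2006).

\bibitem[BCJR25]{BCJR} Q.~Bai, S.~Carmeli, B.~Juran and F.~Riedel, \emph{On the $K$-theory of algebraic tori}, preprint, 2025.

\bibitem[BDM19]{BDM} M.~Ballard, A.~Duncan and P.~McFaddin, \emph{On derived categories of arithmetic toric varieties}, Ann. K-Theory 4 (2019).

\bibitem[Bar17]{Barwick} C.~Barwick, \emph{Spectral Mackey functors and equivariant algebraic $K$-theory (I)}, Adv. Math. 304 (2017).

\bibitem[CC25]{CC} M.~E.~Calle and D.~Chan, \emph{A genuine $G$-spectrum for the cut-and-paste $K$-theory of $G$-manifolds}, preprint, 2025.

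\bibitem[CT20]{CT} A.-M.~Castravet and J.~Tevelev, \emph{Derived category of moduli of pointed curves. I}, Algebr. Geom. 7 (2020).

\bibitem[FLTZ11]{FLTZ} B.~Fang, C.-C.~M.~Liu, D.~Treumann and E.~Zaslow, \emph{A categorification of Morelli's theorem}, Invent. Math. 186 (2011).

\bibitem[Iri09]{Iritani} H.~Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. 222 (2009).

\bibitem[Kaw06]{Kawamata} Y.~Kawamata, \emph{Derived categories of toric varieties}, Michigan Math. J. 54 (2006).

\bibitem[MP97]{MP} A.~S.~Merkurjev and I.~A.~Panin, \emph{$K$-theory of algebraic tori and toric varieties}, K-Theory 12 (1997).

\bibitem[Mer17]{Merling} M.~Merling, \emph{Equivariant algebraic $K$-theory of $G$-rings}, Math. Z. 285 (2017).

\bibitem[MNS+25]{SKG} M.~Merling, M.~Ng, J.~Semikina, A.~Send\'on Blanco and L.~Williams, \emph{Scissors congruence $K$-theory for equivariant manifolds}, preprint, 2025.

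\bibitem[Mil63]{Milnor} J.~Milnor, \emph{Morse theory}, Ann. of Math. Studies 51, Princeton University Press, 1963.

\bibitem[Rob85]{Roberts} M.~Roberts, \emph{Equivariant Milnor numbers and invariant Morse approximations}, J. London Math. Soc. (2) 31 (1985).

\bibitem[Ste94]{Stembridge} J.~R.~Stembridge, \emph{Some permutation representations of Weyl groups associated with the cohomology of toric varieties}, Adv. Math. 106 (1994).

\bibitem[VV03]{VV} G.~Vezzosi and A.~Vistoli, \emph{Higher algebraic $K$-theory for actions of diagonalizable groups}, Invent. Math. 153 (2003).

\bibitem[Was69]{Wasserman} A.~G.~Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969).

\bibitem[Xie18]{Xie} F.~Xie, \emph{Toric surfaces over an arbitrary field}, Pacific J. Math. 296 (2018).

\end{thebibliography}
\end{document}
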